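\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\tr}{\operatorname{tr}}

\title{A stabilized parametric flow and the existence of spheres with constant anisotropic mean curvature in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the existence of two-spheres with constant anisotropic mean curvature in a closed three-manifold with a smooth elliptic surface energy $\gamma(x,n)$. The energy need not be even in the normal $n$ or close to the area. Using a stabilizing function, we construct a conformally invariant majorant of the surface energy, which in general cannot be convex, and a symmetric positive definite matrix $Z$ that puts its Euler--Lagrange operator into Cordes form. The gradient flow weighted by $Z$ dissipates the energy, and its set of solutions is compact and connected. These properties replace the Palais--Smale condition. We prove that if the universal cover of the manifold is not contractible, then there is a branched immersed sphere of anisotropic mean curvature $\lambda$ for $\lambda=0$ and for almost every $\lambda\in\R$. This extends the Sacks--Uhlenbeck theorem in dimension three, and the almost-everywhere existence theorem of Cheng and Zhou, to all elliptic surface energies. In an arbitrary closed three-manifold such spheres exist for almost every $\lambda$ above an isoperimetric threshold, which is zero for periodic media in $\R^3$ and is sharp for hyperbolic manifolds.
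\end{abstract}

\section{Introduction}

The energy of an interface in a crystalline material depends on its orientation, and in an inhomogeneous material also on its position. An interface at rest under surface diffusion has constant chemical potential, that is, constant anisotropic mean curvature. In a homogeneous medium the Wulff construction gives such an equilibrium of spherical type for each positive value of the constant. In an inhomogeneous medium or a curved space there is no such construction, and the equilibria have to be found as saddle points.

Let $N$ be a smooth, closed, connected, oriented Riemannian three-manifold. Let $\gamma(x,n)>0$ be a smooth function on its unit tangent bundle, extended by $\gamma(x,cn)=c\gamma(x,n)$ for $c\ge0$. The Cahn--Hoffman vector and the Hessian matrix are $\xi=\nabla_z\gamma(x,z)|_{z=n}$ and $\bH_\gamma=\nabla_z^2\gamma(x,z)|_{z=n}$. For $u:\Sp\to N$, let $u_1,u_2$ be the derivatives along a positive orthonormal frame. The surface energy of $u$ is
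\begin{equation}
W(u)=\int_{\Sp}\gamma(u,u_1\times u_2).
\end{equation}
Where $u$ is an immersion with normal $n=u_1\times u_2/|u_1\times u_2|$, the anisotropic mean curvature $\mu$ is defined by $dW(u)\varphi=\int\mu\,\varphi\cdot(u_1\times u_2)$. In terms of the shape operator $S=\nabla n$,
\begin{equation}\label{mu}
\mu=\tr(\bH_\gamma S)+\mu_0(x,n)
\end{equation}
with a smooth function $\mu_0$. For $\gamma\equiv1$, $\mu$ is the sum of the principal curvatures.

A map is \emph{conformal} if $|u_1|=|u_2|$ and $u_1\cdot u_2=0$. For $\lambda\in\R$, a \emph{$\lambda$-sphere} is a nonconstant conformal map $u\in C^1\cap H^2(\Sp,N)$ with two properties:

(i) outside a finite set, $u$ is a smooth immersion with $\mu\equiv\lambda$;

(ii) each point of that set is a branch point: in local coordinates centered there, $\partial_wu=w^m\Psi(w)$ with an integer $m\ge1$, $\Psi$ continuous and $\Psi(0)\neq0$.

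For $\gamma\equiv1$, Sacks and Uhlenbeck \cite{SU} found a $0$-sphere in every closed manifold whose universal cover is not contractible, and Struwe \cite{St85} gave an approach by the heat flow. Cheng and Zhou \cite{CZ} found $\lambda$-spheres in every Riemannian three-sphere for almost every $\lambda$, and for every $\lambda$ under a curvature assumption. Gao and Zhu \cite{GZ} treated prescribed mean curvature in higher codimension. All of these works replace the area by the Dirichlet integral.

For anisotropic energies, min-max theory has been developed with varifolds. In response to a question of Allard \cite{Al}, De Philippis and De Rosa \cite{DD} constructed closed surfaces of constant anisotropic mean curvature in three-manifolds, without control of the topology; see also \cite{DDL}. The closest work to ours is that of De Rosa, Halavati and Wang \cite{DHW}, who construct anisotropic minimal surfaces with a genus bound. These theories use unoriented surfaces, which corresponds to $\gamma(x,-n)=\gamma(x,n)$. On the parametric side, Morrey \cite{Mo} introduced majorants of Dirichlet type, now called dominance functions. The theory of Hildebrandt and von der Mosel \cite{HM} concerns minimizers and assumes a strictly convex dominance function; see \cite{OM} for Finsler areas. A convex one need not exist (section 5.3), and without convexity even smooth strongly polyconvex integrals in the plane can have irregular critical points \cite{Sz} and singular minimizers \cite{GT}. To our knowledge, the existence of $\lambda$-spheres has been open for general $\gamma$ when $\lambda\ne0$, and for general non-even $\gamma$ when $\lambda=0$.

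Our use of a quadratic majorant is suggested by work of Bao, Jiang and Li \cite{BJL} from the numerical analysis of surface diffusion, extended to surfaces in \cite{BL}. They write the anisotropic curvature with a symmetric positive definite matrix containing a stabilizing function. This function does not affect the geometric equation. It can therefore be chosen to enforce one pointwise inequality, which yields a quadratic majorant of the energy and a stable evolution however large the anisotropy is. We use an analogous freedom for an existence problem. The inequality that we enforce is a condition of Cordes type \cite{Co,Ca}, which controls second derivatives without convexity.

The aim of this paper is to construct $\lambda$-spheres under the sole assumption of ellipticity,
\begin{equation}\label{ell}
\tau\cdot\bH_\gamma(x,n)\tau>0\qquad\text{for all unit vectors }\tau\perp n.
\end{equation}
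Theorem \ref{main} gives them for $\lambda=0$ and almost every $\lambda$ when the universal cover of $N$ is not contractible, and for almost every $\lambda$ above a threshold in every $N$. For even $\gamma$ and $\lambda=0$ this overlaps with \cite{DHW}, whose method works with embedded surfaces, whereas ours does not.

Section 2 introduces the stabilized energy and the matrix $Z$. Section 3 constructs the flow and states the main results, which are proved in section 4. Section 5 gives examples and section 6 concludes. The regularity of the limiting maps is proved in Appendix A.

\section{A stabilized variational formulation and its properties}

We assume \eqref{ell} throughout. Constants denoted by $C$ may depend on $N$, $\gamma$ and $\lambda$.

\subsection{The stabilized energy density}
By \eqref{ell} and compactness, there are $k,m_0>0$ such that
\[
\Phi(x,z):=\gamma(x,z)-k|z|
\]
is convex in $z$ and $\Phi\ge m_0|z|$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,-2]$, $\chi=1$ on $[0,\infty)$ and $0\le\chi'\le1$. For $\delta_0\in(0,1)$, define the \emph{stabilizing function} $h$ on $[0,\infty)$ by
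\[
h'(s)=\chi\bigl(\delta_0\log(2s/m_0)\bigr),\qquad h(s)=s\quad\text{for }s\ge m_0/2 .
\]
It is constant near $0$, and
\begin{equation}\label{h}
0\le h'\le1,\qquad 0\le sh''\le\delta_0,\qquad 0\le h-s\le h-sh'\le h(0).
\end{equation}
For $p=(p_1,p_2)\in(T_xN)^2$, $p\neq0$, put
\[
D=\tfrac12|p|^2,\qquad z=p_1\times p_2,\qquad s=\Phi(x,z)/D,\qquad\alpha=k+h(s)-sh'(s)\ge k,
\]
and define
\begin{equation}\label{G}
G(x,p)=kD+D\,h(s),\qquad G(x,0)=0.
\end{equation}
Recall that $|z|\le D$, with equality exactly when $p$ is conformal.

\begin{lemma}[majorization]\label{maj}
The function $G$ is smooth for $p\ne0$, homogeneous of degree two in $p$, and invariant under rotations of the domain frame. Moreover,
\begin{gather}
kD\le G\le CD,\qquad 0\le G-\gamma(x,z)\le C(D-|z|),\label{dom}\\
G_{p_i}\cdot p_j-G\delta_{ij}=\alpha\,(p_i\cdot p_j-D\delta_{ij}).\label{stress}
\end{gather}
\end{lemma}
\begin{proof}
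Smoothness across $z=0$ holds because $h$ is constant near $0$. Homogeneity, invariance and the first bound are clear. We have
\[
G-\gamma=k(D-|z|)+D\,(h(s)-s).
\]
The last term vanishes if $|z|\ge D/2$, and otherwise lies between $0$ and $2h(0)(D-|z|)$. Finally, $G_{p_i}=\alpha p_i+h'\Phi_{p_i}$, $G=\alpha D+h'\Phi$ and $\Phi_{p_i}\cdot p_j=\Phi\delta_{ij}$, which gives \eqref{stress}.
\end{proof}

\subsection{A symmetric positive definite matrix}
Define symmetric endomorphisms of $T_xN$ by
\begin{equation}\label{Z}
A^{ij}=\tfrac12\bigl(G_{p_ip_j}+G_{p_jp_i}\bigr),\qquad Z=A^{11}+A^{22}.
\end{equation}
If $z=0$ and $p\ne0$, then $A^{ij}=(k+h(0))\delta_{ij}I$. We use this value also at $p=0$.

Let $z\ne0$ and $n=z/|z|$. Along the line $p_i+t\zeta_iy$ the cross product equals $z+t\,y\times\eta$, where $\eta=\zeta_1p_2-\zeta_2p_1$. The vector $y\times\eta-(y\cdot n)\,n\times\eta$ is parallel to $n$, and $\Phi_{zz}n=0$. Hence the second derivative of $\Phi$ along this line is $(y\cdot n)^2\sum a^{ij}\zeta_i\zeta_j$, where the symmetric matrix $a$ is given by
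\[
\sum a^{ij}\zeta_i\zeta_j=|z|^{-1}(n\times\eta)\cdot\Phi_{zz}(x,n)(n\times\eta)\ge0 .
\]
Differentiating \eqref{G} twice gives $\ddot G=\alpha\ddot D+h'\ddot\Phi+h''(\dot\Phi-s\dot D)^2/D$. Therefore
\begin{equation}\label{A}
A^{ij}=\alpha\delta_{ij}I+h'a^{ij}nn^T+\tfrac12(v_iv_j^T+v_jv_i^T),\qquad v_i=\sqrt{h''/D}\,(\Phi_{p_i}-sp_i).
\end{equation}
In particular $Z\ge2kI$. By homogeneity and compactness the $A^{ij}$ are bounded, and $Z\le C_ZI$ with $C_Z$ depending on $\delta_0$.

For $Q=(Q_{ij})$ with $Q_{ij}=Q_{ji}\in T_xN$, put $|Q|^2=\sum|Q_{ij}|^2$ and
\[
M(x,p)Q=Q_{11}+Q_{22}-Z^{-1}\sum A^{ij}Q_{ij}.
\]

\begin{theorem}[choice of the stabilizing function]\label{cordes}
If $\delta_0$ is small enough, there is $\theta<1$ such that
\begin{equation}\label{key}
|M(x,p)Q|\le\theta|Q|\qquad\text{for all }x,\ p,\ Q.
\end{equation}
\end{theorem}
\begin{proof}
If $z=0$, then $M=0$. Otherwise, after a rotation of the domain frame and a scaling, $p_1\perp p_2$, $|p_1|=1$ and $|p_2|=\sigma\in(0,1]$. Then $m_0\sigma\le s\le C\sigma$, $|\Phi_{p_1}|\le C\sigma$ and $|\Phi_{p_2}|\le C$. With \eqref{h} we obtain
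\begin{equation}\label{sizes}
\begin{gathered}
|a^{11}|\le C\sigma,\qquad|a^{12}|\le C,\qquad|a^{22}|\le C/\sigma,\\
|v_1|^2\le C\delta_0\sigma,\qquad|v_2|^2\le C\delta_0/\sigma,
\end{gathered}
\end{equation}
where $C$ is independent of $\delta_0$. For $y\in T_xN$ write $y_n=y\cdot n$, $c_i=v_i\cdot y$ and $\nu_i=v_i\cdot n$. By \eqref{A},
\begin{align*}
A^{11}y\cdot A^{22}y-|A^{12}y|^2
={}&\alpha^2|y|^2+\alpha(c_1^2+c_2^2)+\bigl(\alpha h'\tr a+(h')^2\det a\bigr)y_n^2\\
&+h'y_n\bigl[a^{11}c_2\nu_2+a^{22}c_1\nu_1-a^{12}(c_1\nu_2+c_2\nu_1)\bigr]\\
&-\tfrac14|c_2v_1-c_1v_2|^2 .
\end{align*}
The first line on the right is at least $k^2|y|^2$. By \eqref{sizes}, the other two are bounded in absolute value by $C\delta_0|y|^2$. Fix $\delta_0$ so that the total is at least $k^2|y|^2/2$.

Let $e$ be a unit vector and $y=Z^{-1}e$, so that $A^{11}y+A^{22}y=e$. By symmetry,
\[
e\cdot MQ=A^{22}y\cdot Q_{11}-2A^{12}y\cdot Q_{12}+A^{11}y\cdot Q_{22}.
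\]
The Cauchy inequality gives
\begin{align*}
(e\cdot MQ)^2&\le\bigl(|A^{11}y|^2+|A^{22}y|^2+2|A^{12}y|^2\bigr)|Q|^2\\
&=\bigl(1-2(A^{11}y\cdot A^{22}y-|A^{12}y|^2)\bigr)|Q|^2\le(1-k^2/C_Z^2)\,|Q|^2 ,
\end{align*}
which proves \eqref{key}.
\end{proof}

From now on $\delta_0$ is fixed.

\begin{remark}
At a conformal $p\ne0$ one finds $G_{p_i}=\gamma(x,n)p_i-(\xi\cdot p_i)n$. This is the flux obtained by applying the surface energy matrix of \cite{BJL,BL} to $p_i$, and it does not involve the stabilization. There $Z=2k(I-nn^T)+(\tr\bH_\gamma)nn^T$. The function $h$ acts only far from conformal matrices. With the unstabilized choice $h(s)=s$, the coefficient $a^{22}$ would make $Z$ unbounded.
\end{remark}

\subsection{The variational formulation}
Embed $N$ isometrically in $\R^d$. On a tubular neighborhood, let $\Pi$ be the nearest point projection and $P=P(x)$ the orthogonal projection onto $T_{\Pi(x)}N$. We write $\nabla u$ and $\nabla^2u$ for the differential and the Hessian of $u$ as a map into $\R^d$, and set
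\[
E(u)=\int G(u,\nabla u),\qquad\cD(u)=\frac12\int|\nabla u|^2 .
\]
Let $\cY$ be the component of the Banach manifold $C^0\cap H^1(\Sp,N)$ that contains the constants, and let $\tilde\cY$ be its universal cover. The one-form $\varphi\mapsto\int\varphi\cdot(u_1\times u_2)$ on $\cY$ is closed by Stokes' theorem. Let $V$, the enclosed volume, be a primitive on $\tilde\cY$, and put
\[
J=J_\lambda=E-\lambda V .
\]
Paths in $\cY$ will be lifted to $\tilde\cY$ without change of notation.

The function $G_p$ is locally Lipschitz and smooth for $p\ne0$, and every $u\in H^2$ satisfies
\begin{equation}\label{zero}
\nabla^2u=0\quad\text{a.e. on }\{\nabla u=0\}.
\end{equation}
So we may integrate by parts. For $u\in H^2$ this gives $dJ(u)\varphi=-\int\cT(u)\cdot\varphi$, where
\begin{equation}\label{T}
\cT(u)=\sum A^{ij}(u,\nabla u)\,P\nabla^2_{ij}u+b(u,\nabla u).
\end{equation}
In normal coordinates $b=\sum G_{p_ix}p_i-G_x+\lambda\,p_1\times p_2$, so $b$ is continuous and $|b|\le C|p|^2$. We use \eqref{T} on flat domains too. Since $E$ and $dV$ are conformally invariant,
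\begin{equation}\label{conf}
\cT(u\circ\psi)=|\psi'|^2\,\cT(u)\circ\psi
\end{equation}
for orientation preserving conformal diffeomorphisms $\psi$. By \eqref{dom}, $E-W$ attains its minimum at a conformal immersion. Hence
\begin{equation}\label{geo}
\cT(u)=(\lambda-\mu)\,u_1\times u_2\qquad\text{for conformal immersions }u .
\end{equation}

Let $\chi_N$ be a cutoff function with values in $[0,1]$, equal to one near $N$ and supported in the tubular neighborhood. For $x,p_i,Q_{ij}\in\R^d$ define $\bM(x,0)=0$ and
\begin{align*}
\bM(x,p)Q&=\chi_N(x)\frac{|Pp|}{|p|}M(\Pi x,Pp)(PQ),\\
\bb(x,p)&=\chi_N(x)\Bigl[(Z^{-1}b)(\Pi x,Pp)-\sum\Pi''(x)(p_i,p_i)\Bigr].
\end{align*}
Then $\bM$ is continuous for $p\ne0$ and has norm at most $\theta$, while $\bb$ is continuous with $|\bb|\le C|p|^2$. For maps into $N$ we have $P\Delta u=\Delta u-\sum\Pi''(u)(u_i,u_i)$, and thus
\begin{equation}\label{ext}
Z^{-1}\cT(u)=\Delta u-\bM(u,\nabla u)\nabla^2u+\bb(u,\nabla u).
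\end{equation}

\section{An energy-dissipative flow and its properties}

We consider the weighted gradient flow $Z\partial_tu=\cT(u)$ on $\Sp$. A matrix in front of the time derivative has been used for anisotropic curve shortening in \cite{DN}. With $\cL=\partial_t-\Delta$, the flow reads
\begin{equation}\label{flow}
\cL u+\bM(u,\nabla u)\nabla^2u=\bb(u,\nabla u).
\end{equation}
We do not know whether its solutions are unique or smooth, and neither property will be used.

\subsection{Linear estimates}
Let $0<T\le2$, $\Sigma_T=\Sp\times(0,T)$, $2<q<3$ and $r=4q/(4-q)>2q$. Put $\mathbb X=W^{2-2/q,q}(\Sp,\R^d)$ and $\mathbb W_T=W^{2,1}_q(\Sigma_T,\R^d)$, with the norm
\[
\|u\|_T=\|\partial_tu\|_{L^q(\Sigma_T)}+\|\nabla^2u\|_{L^q(\Sigma_T)}+\|\nabla u\|_{L^r(\Sigma_T)}+\max_{0\le t\le T}\|u(t)\|_{\mathbb X}.
\]
We use the standard $L^q$ theory of the heat equation \cite{LSU}: the map $u\mapsto(u(0),\cL u)$ is an isomorphism from $\mathbb W_T$ onto $\mathbb X\times L^q$, and its inverse is bounded independently of $T\le2$. Bounded subsets of $\mathbb W_T$ are precompact in
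\[
\mathbb C_T:=C\bigl([0,T];C^0\cap H^1(\Sp,\R^d)\bigr),
\]
and their gradients are precompact in $L^{2q}(\Sigma_T)$.

On $\Sp$ the Bochner formula gives $\|\nabla^2u\|_{L^2}\le\|\Delta u\|_{L^2}$. Expanding $\|\cL u\|^2_{L^2}$, we get
\begin{equation}\label{L2}
\|\nabla^2u\|_{L^2(\Sigma_T)}^2\le\|\cL u\|_{L^2(\Sigma_T)}^2+\|\nabla u(0)\|_{L^2}^2 .
\end{equation}
By the Riesz--Thorin theorem we can therefore fix $q$ so close to $2$ that, for zero initial data, the operator $\cL u\mapsto\nabla^2u$ has norm less than $1/\theta$ on $L^q(\Sigma_2)$. A Neumann series now shows the following. For any measurable coefficient $M_0$ of norm at most $\theta$, the problem $\cL u+M_0\nabla^2u=f$ with given $u(0)\in\mathbb X$ has a unique solution in $\mathbb W_T$, and
\begin{equation}\label{lin}
\|u\|_T\le C_0\bigl(\|u(0)\|_{\mathbb X}+\|f\|_{L^q(\Sigma_T)}\bigr),
\end{equation}
with $C_0$ independent of $M_0$ and $T$.

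\begin{lemma}[passage to the limit]\label{limit}
Let $u^j\rightharpoonup u$ in $\mathbb W_T$. Let the coefficients $M_j$ have norm at most $\theta$ and converge to $\bM(u,\nabla u)$ in measure on $\{\nabla u\ne0\}$. If $\cL u^j+M_j\nabla^2u^j\to f$ in $L^2$, then $\cL u+\bM(u,\nabla u)\nabla^2u=f$.
\end{lemma}
\begin{proof}
Put $e^j=u^j-u$. By \eqref{zero} and dominated convergence,
\[
\cL e^j+M_j\nabla^2e^j\to f-\cL u-\bM(u,\nabla u)\nabla^2u\quad\text{in }L^2.
\]
Since $\cL e^j\rightharpoonup0$, the inner product of the left side with $\cL e^j$ tends to zero. By \eqref{L2} and $\nabla e^j(0)\to0$ in $L^2$, this inner product is at least $(1-\theta)\|\cL e^j\|_{L^2}^2-o(1)$. Hence $\cL e^j$ and $\nabla^2e^j$ tend to zero in $L^2$, and the limit above vanishes.
\end{proof}

\subsection{Solvability and energy dissipation}
A \emph{solution} is a map $u\in\mathbb W_T$ that satisfies \eqref{flow} and whose initial value maps into $N$. It then maps into $N$ at all times. Indeed, as long as $\chi_N(u)=1$, we have $\cL u=g-\sum\Pi''(u)(u_i,u_i)$ with $g$ tangent to $N$ at $\Pi(u)$. So the normal vector $e=u-\Pi(u)$ satisfies
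\[
\cL e=g-\Pi'(u)\cL u\in T_{\Pi(u)}N .
\]
Thus $e\cdot\cL e=0$, and $\int|e|^2$ does not increase.

By Lemma \ref{limit}, a sequence of solutions that is bounded in $\mathbb W_T$ has a subsequence converging in $\mathbb C_T$ to a solution. The next result is an analogue of Kneser's theorem for ordinary differential equations without uniqueness, and we prove it by Tonelli's method of delays; see \cite{Ha} for the classical setting.

\begin{theorem}[existence and connectedness]\label{kneser}
For each $R>0$ there is $T_0\in(0,1]$ with the following property. If $u^0$ maps into $N$ and $\|u^0\|_{\mathbb X}\le R$, then the set of solutions on $[0,T_0]$ with $u(0)=u^0$ is nonempty, compact and connected in $\mathbb C_{T_0}$. All of them satisfy $\|u\|_{T_0}\le R_1:=C_0(R+2)$.
\end{theorem}
\begin{proof}
H\"older's inequality gives $\|\bb(u,\nabla u)\|_{L^q(\Sigma_t)}\le Ct^{\kappa}\|u\|_t^2$ with $\kappa=1/q-2/r>0$. Choose $T_0$ with $CT_0^\kappa R_1^2\le1/2$. For a solution, the left side is continuous in $t$ and starts from zero. As long as it is at most $1$, \eqref{lin} gives $\|u\|_t\le R_1$, so it is at most $1/2$. This proves the bound, and compactness follows.

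For $\eta>0$, let $M_\eta[u]$ and $b_\eta[u]$ vanish for $t\le\eta$. For $t>\eta$, let them be the values of $\min\{1,|\nabla u|/\eta\}\,\bM(u,\nabla u)$ and $\bb(u,\nabla u)$ at time $t-\eta$. Consider
\begin{equation}\label{delay}
\mathcal A_\eta(u):=\cL u+M_\eta[u]\nabla^2u-b_\eta[u]=f,\qquad u(0)=u^0,\qquad\|f\|_{L^q}\le1 .
\end{equation}
Once $u$ is known up to time $i\eta$, this is a linear problem up to time $(i+1)\eta$. Its coefficients are continuous functions of the known values of $(u,\nabla u)$. By induction and \eqref{lin}, it has a unique solution on $[0,T_0]$, which satisfies $\|u\|_{T_0}\le R_1$ and depends continuously on $f\in L^q$. If $\eta\to0$ and $f\to0$, a subsequence of these maps converges in $\mathbb C_{T_0}$, and the delayed gradients converge in $L^{2q}$. The limit solves \eqref{flow} by Lemma \ref{limit}. This proves existence.

Suppose that the set of solutions splits into two nonempty compact sets at distance $3\epsilon>0$, and pick $u'$ in one and $u''$ in the other. By \eqref{zero} and dominated convergence, $\mathcal A_\eta(u')$ and $\mathcal A_\eta(u'')$ tend to zero in $L^q$ as $\eta\to0$. Solving \eqref{delay} for $f$ on the segment between them gives a path from $u'$ to $u''$. This path contains a point at distance at least $\epsilon$ from all solutions. As $\eta\to0$, a subsequence of these points converges to a solution, which is a contradiction.
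\end{proof}

\begin{proposition}[energy dissipation]\label{diss}
Along a solution with $u(0)\in\cY$, the functions $J$ and $V$ are absolutely continuous, and
\begin{equation}\label{law}
\frac{dJ}{dt}=-\int_{\Sp}\cT(u)\cdot Z^{-1}\cT(u),\qquad\Bigl|\frac{dV}{dt}\Bigr|\le C\|\cT(u)\|_{L^2}\|\nabla u\|_{L^4}^2 .
\end{equation}
Moreover, there is $\epsilon_0>0$ such that
\begin{equation}\label{cont}
\int_{\Sigma_T}|\nabla u|^4\le\epsilon_0\quad\Longrightarrow\quad\|u\|_T\le2C_0\|u(0)\|_{\mathbb X}.
\end{equation}
\end{proposition}
\begin{proof}
Mollify $u$ in time and apply $\Pi$. For the resulting maps, $dJ/dt=-\int\cT\cdot\partial_tu$ and $dV/dt=\int\partial_tu\cdot(u_1\times u_2)$. On compact subintervals of $(0,T)$ they converge to $u$ in $W^{2,1}_2$ and uniformly in $\cY$, and their gradients converge in $L^4$. By \eqref{zero} the values of $\cT$ converge in $L^2$. So both identities hold for $u$, and $\partial_tu=Z^{-1}\cT(u)$ gives \eqref{law}. Since $1/q=1/4+1/r$, we have $\|\bb\|_{L^q}\le C\|\nabla u\|_{L^4(\Sigma_T)}\|u\|_T$. For small $\epsilon_0$ this term is absorbed in \eqref{lin}.
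\end{proof}

\subsection{Main results}
A \emph{sweepout} is a smooth map $U:[0,1]\times\Sp\to N$, constant on $\{0\}\times\Sp$ and on $\{1\}\times\Sp$, whose induced map $\mathbb S^3\to N$ is not null-homotopic. Define the width and the isoperimetric threshold by
\[
W_0=\inf_{U\text{ sweepout}}\ \max_{s}W(U(s,\cdot)),\qquad
\lambda_*=\inf_U\frac{W(U|_{\Sp})}{\int_{B^3}U^*\mathrm{vol}_N}.
\]
The second infimum is over smooth maps of the closed unit ball into $N$ for which the denominator is positive. Thus $0\le\lambda_*<\infty$.

\begin{theorem}[existence of spheres]\label{main}
Assume that $\gamma$ satisfies \eqref{ell}.

{\rm(i)} If the universal cover of $N$ is not contractible, then there is a $0$-sphere $u$ with $W(u)\le W_0<\infty$, and there is a $\lambda$-sphere for almost every $\lambda\in\R$.

{\rm(ii)} For every $N$, there is a $\lambda$-sphere for almost every $\lambda>\lambda_*$.
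\end{theorem}

The proof occupies the next section.

\section{Existence of spheres}

We first show that approximate critical points produce a $\lambda$-sphere. If there were none, the flow would satisfy uniform estimates, and we then show that it would lower a min-max value.

\subsection{Compactness}
By \eqref{ext}, an $H^2$ map into $N$ satisfies
\begin{equation}\label{pt}
|\Delta u|\le\theta|\nabla^2u|+C|\nabla u|^2+C|\cT(u)|.
\end{equation}
Let $\psi$ be a cutoff function on $\Sp$ or on a flat domain. Integration by parts gives
\[
\int\psi^2|\nabla^2u|^2\le\int\psi^2|\Delta u|^2+C\int|\psi||\nabla\psi||\nabla u||\nabla^2u|.
\]
Since $\theta<1$, it follows that
\begin{equation}\label{loc1}
\int\psi^2|\nabla^2u|^2\le C\int\bigl(|\nabla\psi|^2|\nabla u|^2+\psi^2|\nabla u|^4+\psi^2|\cT(u)|^2\bigr).
\end{equation}
If $\psi$ is supported in a disc $B$ of radius at most one, the Sobolev inequality for $\psi|\nabla u|^2\in W^{1,1}_0(B)$ gives
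\[
\int\psi^2|\nabla u|^4\le C\int_B|\nabla u|^2\int\bigl(\psi^2|\nabla^2u|^2+|\nabla\psi|^2|\nabla u|^2\bigr).
\]
Hence there is $e_*>0$ such that $\int_B|\nabla u|^2\le e_*$ implies
\begin{equation}\label{loc2}
\int\psi^2\bigl(|\nabla^2u|^2+|\nabla u|^4\bigr)\le C\int\bigl(|\nabla\psi|^2|\nabla u|^2+\psi^2|\cT(u)|^2\bigr).
\end{equation}
For $u\in H^2(\Sp,N)$, let $\rho(u)$ be the largest $\rho\le1$ such that $\int_B|\nabla u|^2\le e_*$ for all discs $B$ of radius $\rho$. A covering with bounded overlap yields
\begin{equation}\label{glob}
\int_{\Sp}\bigl(|\nabla^2u|^2+|\nabla u|^4\bigr)\le C\bigl(\rho(u)^{-2}\cD(u)+\|\cT(u)\|_{L^2}^2\bigr).
\end{equation}

\begin{lemma}[entire solutions]\label{entire}
Let $v\in H^2_{\rm loc}(\R^2,N)$ satisfy $\cT(v)=0$ and $0<\cD(v)<\infty$. Then $v$ extends to a $\lambda$-sphere on $\Sp=\R^2\cup\{\infty\}$.
\end{lemma}

The proof is given in Appendix A. The next step is the rescaling argument of \cite{SU,St85}.

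\begin{proposition}[compactness]\label{comp}
Let $u^j\in H^2(\Sp,N)$ satisfy
\[
\inf_j\cD(u^j)>0,\qquad\limsup_jE(u^j)\le\Lambda<\infty,\qquad\rho(u^j)\|\cT(u^j)\|_{L^2}\to0 .
\]
Then there is a $\lambda$-sphere $v$ with $W(v)\le\Lambda$.
\end{proposition}
\begin{proof}
We may assume that $\rho_j=\rho(u^j)$ converges. If the limit is positive, \eqref{glob} bounds $u^j$ in $H^2(\Sp)$, and we let $v^j$ be $u^j$ in fixed stereographic coordinates. If $\rho_j\to0$, choose a disc of radius $\rho_j$ on which $\int|\nabla u^j|^2=e_*$. Let $v^j$ be $u^j$ in dilated stereographic coordinates in which this disc is the unit disc. The conformal factor is $O(\rho_j)$, and for large $j$ each fixed disc $B$ of radius $1/2$ has $\int_B|\nabla v^j|^2\le e_*$.

In both cases $\cT(v^j)\to0$ in $L^2(\R^2)$ by \eqref{conf}, and $v^j$ is bounded in $H^2_{\rm loc}$ by \eqref{glob} or \eqref{loc2}. A subsequence converges weakly in $H^2_{\rm loc}$ and strongly in $W^{1,4}_{\rm loc}$ to a map $v$ with $E(v)\le\Lambda$. It is not constant, by strong $H^1$ convergence on $\Sp$ in the first case and on the unit disc in the second. On $\{\nabla v\ne0\}$ the bounded coefficients in \eqref{T} converge locally in measure, so $\cT(v)=0$ there. On $\{\nabla v=0\}$ this holds by \eqref{zero}. Lemma \ref{entire} and \eqref{dom} finish the proof.
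\end{proof}

\subsection{A mountain pass theorem}
Let $\cC=\{y\in\tilde\cY:\cD(y)=0\}$ be the set of lifts of constant maps. The functional $J$ is constant on each path component of $\cC$.

\begin{lemma}[maps of small energy]\label{small}
There are $e_0,C_1>0$ and a continuous retraction $\pi$ of $\{y\in\tilde\cY:\cD(y)\le e_0\}$ onto $\cC$ such that
\begin{equation}\label{well}
\tfrac k2\cD(y)\le J(y)-J(\pi(y))\le C_1\cD(y).
\end{equation}
\end{lemma}
\begin{proof}
Let $U(t)=e^{t\Delta}u$. By the embedding of $H^1$ into BMO in dimension two, $\operatorname{dist}(U,N)\le C\cD(u)^{1/2}$, as observed in \cite{ScU}. For small $e_0$, the maps $\Pi(U(t))$, $0\le t\le\infty$, therefore form a homotopy in $\cY$ from $u$ to a constant. It is continuous in $(u,t)$ and fixes the constants. Let $\pi$ be the end of its lift. The energy identity for the heat equation and Ladyzhenskaya's inequality give
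\[
\int_0^\infty\!\!\int|\partial_tU|^2\le\cD(u),\qquad\int_0^\infty\!\!\int|\nabla U|^4\le C\cD(u)^2.
\]
So the volume changes by at most $C\cD(u)^{3/2}$. With \eqref{dom} this gives \eqref{well} for small $e_0$.
\end{proof}

Call a pair $o,o'\in\tilde\cY$ \emph{admissible} if $o\in\cC$, $o'$ is smooth, and either

(a) $o'$ lies in another path component of $\cC$, or

(b) $J(o')<J(o)$.

\noindent Let $c$ be the infimum of $\max_\sigma J$ over paths $\sigma$ from $o$ to $o'$ in $\tilde\cY$. By smoothing with $\Pi\circ e^{t\Delta}$, the infimum may be restricted to \emph{regular} paths, meaning those continuous in $C^2$.

By Lemma \ref{small}, every path from $o$ to $o'$ contains a point with $\cD=e_0$, and $J\ge J(o)+ke_0/2$ at the first such point. In case (a) the same holds starting from $o'$. Hence in both cases
\begin{equation}\label{mp}
c>\max\{J(o),J(o')\}.
\end{equation}

\begin{theorem}[mountain pass]\label{pass}
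Let $o,o'$ be admissible and $\Lambda<\Lambda'$. Suppose that for every $\delta>0$ there are a level $\ell\in[c-\delta,c)$ and a regular path $\sigma$ from $o$ to $o'$ such that
\begin{equation}\label{good}
\max_\sigma J\le c+\delta,\qquad E\le\Lambda\ \text{ on }\ \sigma\cap\{J\ge\ell\}.
\end{equation}
Then there is a $\lambda$-sphere with $W\le\Lambda'$.
\end{theorem}
\begin{proof}
Suppose not. We take $\ell$ and $\sigma$ for a number $\delta\le ke_0/8$, to be fixed in Step 1. A \emph{trajectory} is a lifted solution of \eqref{flow} on some interval $[0,T]$, $T\ge0$, which starts on $\sigma$ and along which $J\ge\ell$. It is \emph{complete} if it ends at the level $J=\ell$.

\emph{Step 1: estimates.} Let $y$ lie on a trajectory and $\cD(y)<e_0$. Follow the trajectory backwards and then $\sigma$, up to the first point with $\cD=e_0$. Along this path $J\le c+\delta$ and $J\circ\pi$ is constant, so $J(\pi(y))\le c+\delta-ke_0/2$. As $J(y)\ge c-\delta$, \eqref{well} gives $C_1\cD(y)\ge ke_0/4$. Thus on all trajectories
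\[
\cD\ge e_1:=\min\{e_0,ke_0/(4C_1)\}.
\]
By Proposition \ref{comp} and our assumption, $\rho(u)\|\cT(u)\|_{L^2}$ has a positive lower bound on the set of $H^2$ maps with $\cD\ge e_1$ and $E\le\Lambda'$. Combine this with $\rho\le1$, \eqref{glob} and \eqref{law}. As long as $E\le\Lambda'$, a trajectory satisfies
\begin{equation}\label{rate}
1+\int_{\Sp}|\nabla u|^4+\Bigl|\frac{dV}{dt}\Bigr|\le-C_2\frac{dJ}{dt}\qquad\text{for a.e. }t,
\end{equation}
where $C_2$ is independent of $\delta$ and $\sigma$. The total decrease of $J$ is at most $2\delta$. Fix $\delta$ so that
\[
2\delta C_2\le\min\{1,\epsilon_0\},\qquad2\delta C_2|\lambda|<\Lambda'-\Lambda .
\]
Since $E=J+\lambda V$, the energy never reaches $\Lambda'$, and \eqref{rate} holds throughout. Hence $J$ decreases strictly along every trajectory, $T\le1$, and by \eqref{cont}
\[
\|u\|_T\le R:=2C_0\max_s\|\sigma(s)\|_{\mathbb X}.
\]

\emph{Step 2: compactness.} By Theorem \ref{kneser}, every trajectory can be continued as a solution for a further time $T_0=T_0(R)$. So every trajectory is part of a complete one. Given complete trajectories with durations $T_j\to T$, continue each by $T_0$. A subsequence converges in $\mathbb C_{T+T_0/2}$ to a solution. The lifts converge along a further subsequence, because $\sigma$ is compact. The limit, restricted to $[0,T]$, is a complete trajectory. In particular the union $\cK\subset\tilde\cY$ of all trajectories is compact.

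For $y\in\cK$, let $O(y)$ be the set of components of the open set $\{J<c\}$ that contain the end point of a complete trajectory through $y$. These components are open. So if $y_j\to y$ in $\cK$ and $O_j\in O(y_j)$, then a subsequence of $(O_j)$ is constant and belongs to $O(y)$. It follows that
\[
\cK_2=\{y\in\cK:O(y)\text{ has at least two elements}\}
\]
is compact, and that $O$ is locally constant on $\cK\setminus\cK_2$. If $J(y)<c$, then $O(y)$ consists of the component containing $y$.

\emph{Step 3: $\cK_2$ is empty.} Otherwise let $y$ minimize $J$ on $\cK_2$. Then $J(y)\ge c>\ell$. By Theorem \ref{kneser}, the solutions on $[0,T_0]$ starting at $y$ form a compact connected set. Hence for some small $t>0$ all of them satisfy $J>\ell$ on $[0,t]$, and their values at time $t$ form a connected set $\mathcal R$. Each of these solutions prolongs a trajectory that ends at $y$, so $\mathcal R\subset\cK$ and $J<J(y)$ on $\mathcal R$. Thus $\mathcal R$ misses $\cK_2$, and $O$ equals one and the same singleton on all of $\mathcal R$. Every complete trajectory through $y$ meets $\mathcal R$. Therefore $O(y)$ is a singleton, a contradiction.

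\emph{Step 4: conclusion.} Assign to $s$ the component of $\{J<c\}$ containing $\sigma(s)$ if $J(\sigma(s))<c$, and the element of $O(\sigma(s))$ if $J(\sigma(s))>\ell$. The two rules agree where both apply, and each is locally constant. By \eqref{mp}, $o$ and $o'$ then lie in the same component of $\{J<c\}$. This component is path connected, which contradicts the definition of $c$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We begin with two preliminary facts.

First, sweepouts exist if the universal cover $\tilde N$ is not contractible, because then $\pi_3(N)\ne0$. If $\pi_2(N)=0$, this follows from the theorems of Hurewicz and Whitehead. Otherwise $\pi_2(N)\cong H^1_c(\tilde N;\mathbb Z)$ is nonzero and torsion free. Its Whitehead group $\Gamma(\pi_2)$ is then nonzero, and the sequence $0=H_4(\tilde N)\to\Gamma(\pi_2)\to\pi_3$ is exact \cite{Wh}.

Second, as in \cite{CM}, $E$ can be made close to $W$ by reparametrization. Let $u^s$, $0\le s\le1$, be a smooth family of maps $\Sp\to N$, and put $g_s=(u^s)^*g_N+\epsilon g_{\Sp}$. The orientation preserving conformal diffeomorphisms $\phi_s:\Sp\to(\Sp,g_s)$ that fix three given points depend continuously on $s$ in $C^\infty$ \cite{ES}. We have $\cD(u^s\circ\phi_s)\le\operatorname{Area}(g_s)$, which tends to the area of $u^s$ as $\epsilon\to0$, uniformly in $s$. So \eqref{dom} gives
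\begin{equation}\label{rep}
E(u^s\circ\phi_s)\le W(u^s)+o(1)\qquad\text{uniformly in }s .
\end{equation}

\emph{The case $\lambda=0$ of} (i). Let $\epsilon>0$. By \eqref{rep} there is a reparametrized sweepout along which $E\le W_0+\epsilon$. The ends of its lift lie in different path components of $\cC$. Otherwise it would be homotopic, with fixed ends, to a path of constant maps, and the induced map of $\mathbb S^3$ would be null-homotopic. So the ends are admissible, and $c\le W_0+\epsilon$. Since $J=E$, condition \eqref{good} holds with $\Lambda=c+\epsilon$. Theorem \ref{pass} gives a $0$-sphere $u^\epsilon$ with $E(u^\epsilon)=W(u^\epsilon)\le W_0+3\epsilon$.

Any $0$-sphere has $\cT(u)=0$ by \eqref{geo}. Then \eqref{pt} and Ladyzhenskaya's inequality give
\[
(1-\theta)\|\Delta u\|_{L^2}\le C\|\nabla u\|_{L^4}^2\le C\cD(u)^{1/2}\|\Delta u\|_{L^2},
\]
so $\cD(u^\epsilon)$ is bounded away from zero. Proposition \ref{comp}, applied as $\epsilon\to0$, yields a $0$-sphere with $W\le W_0$.

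\emph{The case $\lambda\ne0$.} For (i), the ends $o,o'$ of a lifted sweepout are admissible for all $\lambda$. For (ii), fix $\lambda_0>\lambda_*$ and a map $U$ of the ball whose quotient is less than $\lambda_0$. By \eqref{rep}, for a suitable diffeomorphism $\phi$ of $\Sp$, the ends $o,o'$ of a lift of $s\mapsto U(s\phi(\cdot))$ satisfy
\[
0\le E(o')<\lambda_0\bigl(V(o')-V(o)\bigr).
\]
They are admissible for all $\lambda>\lambda_0$. Since $\lambda_0>\lambda_*$ is arbitrary, it suffices to treat almost every $\lambda$ in an open interval, not containing $0$, on which a fixed pair is admissible.

We use Struwe's monotonicity argument \cite{St88}, as is done in \cite{CZ}. Put $\tau=1/|\lambda|$ and $I_\tau=\tau J_\lambda=\tau E-\operatorname{sign}(\lambda)V$. The min-max value $\hat c(\tau)$ of $I_\tau$ is nondecreasing, hence differentiable almost everywhere. Let $\tau$ be a point of differentiability. For small $\epsilon>0$, choose a regular path on which $I_{\tau+\epsilon}\le\hat c(\tau+\epsilon)+\epsilon$. On this path $I_\tau\le\hat c(\tau)+O(\epsilon)$. At those of its points where $I_\tau\ge\hat c(\tau)-\epsilon$,
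\[
E=\frac{I_{\tau+\epsilon}-I_\tau}{\epsilon}\le\frac{\hat c(\tau+\epsilon)-\hat c(\tau)}{\epsilon}+2\le\hat c\,'(\tau)+3 .
\]
Thus \eqref{good} holds with $\Lambda=\hat c\,'(\tau)+3$ and $\ell=c-|\lambda|\epsilon$. Theorem \ref{pass} gives a $\lambda$-sphere, and Theorem \ref{main} is proved.

\section{Examples}

\subsection{Periodic media}
Theorem \ref{main} provides equilibrium shapes of spherical type in a medium where the Wulff construction is not available.

\begin{corollary}[periodic media]
Let $\gamma(x,n)$ be smooth, positive and $\mathbb Z^3$-periodic in $x\in\R^3$, and assume \eqref{ell}. Then $\R^3$ contains a $\lambda$-sphere for almost every $\lambda\in\R$.
\end{corollary}
\begin{proof}
Take $N=\R^3/\mathbb Z^3$. Balls of radius $R$ in $\R^3$ give $\lambda_*\le3\max\gamma/R$, so $\lambda_*=0$. Theorem \ref{main}(ii) applies, and spheres lift to $\R^3$. For $\lambda<0$, apply this to $\gamma(x,-n)$ and reverse the orientation of $\Sp$.
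\end{proof}

\subsection{Sharpness of the threshold}
Let $N$ have constant curvature $-1$ and let $\gamma\equiv1$. Large geodesic balls in $\mathbb H^3$ give $\lambda_*\le2$. Lift a $\lambda$-sphere $u$ to $\mathbb H^3$, and let $f$ be the hyperbolic cosine of the distance from a point. The Hessian of $f$ is $f$ times the metric, and $|\nabla f|<f$. Hence
\[
\Delta(f\circ u)\ge\bigl(2f-|\lambda||\nabla f|\bigr)|u_1|^2 .
\]
Integration over $\Sp$ shows that $|\lambda|>2$. So $\lambda_*=2$, the threshold in (ii) cannot be lowered here, and the topological assumption in (i) cannot be dropped.

\subsection{An energy without a convex majorant}
Suppose that $\tilde G(p)$ is convex, homogeneous of degree two, and at least $\gamma(p_1\times p_2)$, with equality for conformal $p$. Let $p,\hat p$ be orthonormal pairs with normals $n,\hat n$ and $p_2=\hat p_2$. The derivative of $\gamma(p_1\times p_2)$ at $p$ is a subgradient of $\tilde G$. The subgradient inequality at $t\hat p$ reads $t^2\gamma(\hat n)+\gamma(n)\ge t\,\xi(n)\cdot(n+\hat n)$. Hence
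\[
\xi(n)\cdot(n+\hat n)\le2\sqrt{\gamma(n)\gamma(\hat n)} .
\]
Take the regularized $l^1$ energy $\gamma(z)=\sum_{i=1}^3(z_i^2+\epsilon^2|z|^2)^{1/2}$, which satisfies \eqref{ell}, with $n=(1,1,1)/\sqrt3$ and $\hat n=(1,2,2)/3$. As $\epsilon\to0$, the left side tends to $\sqrt3+5/3$ and the right side to the smaller number $2(5\sqrt3/3)^{1/2}$. So for small $\epsilon$ no such $\tilde G$ exists, while Theorem \ref{cordes} applies for every $\epsilon>0$.

\section{Conclusions}

A stabilizing function that leaves the geometric equation unchanged gives every elliptic surface energy in dimension three a conformally invariant majorant whose Euler--Lagrange operator has Cordes form. The associated flow dissipates the energy and has a connected set of solutions, and this is enough for a mountain pass argument. We obtained anisotropic minimal spheres in all closed oriented three-manifolds with noncontractible universal cover, and spheres of constant anisotropic mean curvature for almost every value in the ranges of Theorem \ref{main}. The argument does not exclude branch points or self-intersections, and it does not bound the Morse index. It also leaves open the exceptional null set of values of $\lambda$, as does \cite{CZ} for the area in a general metric.

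\medskip
\begin{center}
\textbf{Appendix A.} Proof of Lemma \ref{entire}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\medskip

Step 5 below follows Simon's estimate for quasiconformal Gauss maps \cite{Si}. Step 6 is the similarity principle of Bers and Vekua.

\emph{Step 1: conformality.} The tensor $G_{p_i}\cdot v_j-G\delta_{ij}$ lies in $W^{1,1}_{\rm loc}$. By the chain rule and $(v_1\times v_2)\cdot v_j=0$, its divergence is $\cT(v)\cdot v_j=0$. By \eqref{stress}, the function $\alpha\,(|v_1|^2-|v_2|^2-2i\,v_1\cdot v_2)$ is entire. It is integrable, so it vanishes. As $\alpha\ge k$, the map $v$ is conformal.

\emph{Step 2: gradient bound.} Suppose that $\int_{B_1}|\nabla v|^2\le e_*$. By \eqref{loc2}, $\|\nabla v\|_{H^1(B_{1/2})}\le C\|\nabla v\|_{L^2(B_1)}$. Let $\psi$ be a cutoff supported in $B_{1/2}$ and equal to one on $B_{1/4}$. Put $\tilde v=\psi(v-\bar v)$, where $\bar v$ is the mean over $B_{1/2}$. By \eqref{ext},
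\[
\|\Delta\tilde v-\bM(v,\nabla v)\nabla^2\tilde v\|_{L^{q_1}}\le C\|\nabla v\|_{L^2(B_1)},\qquad2\le q_1\le3.
\]
The operator $\nabla^2\Delta^{-1}$ is an isometry on $L^2(\R^2)$. By interpolation it has norm less than $1/\theta$ on $L^{q_1}$ for some $q_1>2$. So $I-\bM\nabla^2\Delta^{-1}$ is inverted by the same Neumann series on both spaces. Therefore $\tilde v\in W^{2,q_1}$, and
\begin{equation}\label{eps}
\sup_{B_{1/4}}|\nabla v|\le C\|\nabla v\|_{L^2(B_1)} .
\end{equation}
By scaling, $\nabla v$ is locally H\"older continuous on $\R^2$. On $\{\nabla v\ne0\}$ the system \eqref{T} has H\"older coefficients and satisfies the Legendre--Hadamard condition by \eqref{A}. Schauder theory shows that $v$ is smooth there, and $\mu=\lambda$ by \eqref{geo}.

\emph{Step 3: decay at infinity.} Use the cylindrical coordinates $e^{t+i\vartheta}$. The equation is unchanged by \eqref{conf}, and \eqref{eps} shows that $|\nabla v|\to0$ uniformly as $t\to\infty$. Conformality and Wirtinger's inequality give
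\[
\int_0^{2\pi}|\nabla v|^2d\vartheta=2\int_0^{2\pi}|\partial_\vartheta v|^2d\vartheta\le2\int_0^{2\pi}|\nabla^2v|^2d\vartheta .
\]
Apply \eqref{loc1} with $\psi=\psi(t)$ supported where $t$ is large. The quartic term can be absorbed, so $\int\psi^2|\nabla v|^2\le C\int(\psi')^2|\nabla v|^2$. For $F(T)=\int_{t>T}|\nabla v|^2$ this gives $F(T+1)\le C(F(T)-F(T+1))$. Hence $F$ decays exponentially. By \eqref{eps}, in a complex coordinate $w$ centered at $\infty$,
\begin{equation}\label{decay}
|\nabla v|\le C|w|^{\beta-1}\qquad\text{for some }\beta\in(0,1).
\end{equation}
In particular $v$ extends continuously to $\Sp$. From now on, $w$ is a coordinate on a small disc $B$ centered at an arbitrary point of $\Sp$. The bound \eqref{decay} holds in every case.

\emph{Step 4: finite total curvature.} Put $\varrho=|v_1|$ and $\Gamma_0=\{0\}\cup\{\varrho=0\}$. On $B\setminus\Gamma_0$, \eqref{mu} and \eqref{ell} show that the principal curvatures satisfy $|a_1\kappa_1+a_2\kappa_2|\le C$ with $1/C\le a_i\le C$. Thus $-\kappa_1\kappa_2\ge\kappa_i^2/C-C|\kappa_i|$ for $i=1,2$, and so
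\begin{equation}\label{saddle}
|S|^2\le-C_3\det S+C .
\end{equation}
The Gauss equation gives $-\Delta\log\varrho=(\det S+O(1))\varrho^2$. Hence
\[
|S|^2\varrho^2\le C_3\Delta\log\varrho+C_4\varrho^2 .
\]
By \eqref{decay}, the equation $\Delta U=C_4\varrho^2$ has a continuous solution on $B$. The function $f=C_3\log(|w|\varrho)+U$ is continuous with values in $[-\infty,\infty)$. It equals $-\infty$ exactly on $\Gamma_0$ and satisfies $\Delta f\ge|S|^2\varrho^2$ elsewhere. So $f$ is either subharmonic or identically $-\infty$.

This alternative shows that the open set where $v$ is locally constant is also closed in $\Sp$, hence empty. Therefore $\Gamma_0$ is a closed polar set and has zero length. Since $\Delta f$ is a Radon measure, $|S|^2\varrho^2$ is locally integrable in $B$.

\emph{Step 5: continuity of the normal.} Shrink $B$, and use a positive orthonormal frame of $N$ near $v(0)$ to identify tangent vectors with elements of $\R^3$. Then $\partial_in=Sv_i+O(\varrho)$ off $\Gamma_0$. Almost every line parallel to an axis misses $\Gamma_0$, so $n\in H^1(B,\Sp)$. By \eqref{saddle} and Young's inequality,
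\begin{equation}\label{qc}
|\nabla n|^2\le-C_5\,n\cdot(\partial_1n\times\partial_2n)+C\varrho^2 .
\end{equation}
We use the isoperimetric inequality \cite{We}: if $X,Y\in H^1\cap L^\infty$ are maps of a disc into $\R^3$ with the same trace, then
\[
\Bigl|\int X\cdot(X_1\times X_2)-\int Y\cdot(Y_1\times Y_2)\Bigr|\le C\Bigl(\int|\nabla X|^2+|\nabla Y|^2\Bigr)^{3/2}.
\]
Let $e(t)=\int_{B_t(w_0)}|\nabla n|^2$ for $w_0$ near $0$. Take $X=n$, and let $Y$ be its harmonic extension from $\partial B_t(w_0)$. Then $|Y|\le1$ and $\int|\nabla Y|^2\le\min\{e(t),te'(t)\}$ for a.e.\ $t$. By \eqref{qc} and \eqref{decay},
\[
e(t)\le Cte'(t)+Ce(t)^{3/2}+Ct^{2\beta}.
\]
For small $t$, uniformly in $w_0$, the middle term can be absorbed. So $e\le C_6(te'+t^{2\beta})$, where we may take $C_6\ge1/\beta$. Integration gives $e(t)\le Ct^{1/C_6}$. By Morrey's Dirichlet growth theorem, $n$ is H\"older continuous near $0$.

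\emph{Step 6: branch points.} Near $0$, complete $n$ to a positive orthonormal basis $(\tau_1,\tau_2,n)$ that depends smoothly on $n$. Put $\mathbf t=\tau_1-i\tau_2\in C^0\cap H^1$. By conformality,
\[
\partial_wv=\tfrac12(v_1-iv_2)=\varphi\,\mathbf t,\qquad\varphi=\tfrac12\,\partial_wv\cdot\bar{\mathbf t},\qquad|\varphi|=\varrho/2,
\]
and $\varphi\in H^1_{\rm loc}$ away from $0$. The tension field of a conformal immersion is normal. So in our frame $\partial_{\bar w}\partial_wv$ is a multiple of $n$ up to $O(\varrho^2)$. It follows that
\[
\partial_{\bar w}\varphi=\omega\varphi\quad\text{a.e.},\qquad|\omega|\le C(|\nabla n|+\varrho).
\]
By Step 5, $\int_{B_t(w_0)}|\omega|^2\le Ct^{1/C_6}$. Hence the Cauchy transform $\Omega$ of $\omega$ on a small disc is continuous, lies in $H^1$, and satisfies $\partial_{\bar w}\Omega=\omega$. The function $e^{-\Omega}\varphi$ is holomorphic in the punctured disc and is not identically zero. By \eqref{decay} its singularity at $0$ is removable. Thus
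\[
\partial_wv=w^m\Psi,\qquad m\ge0,\quad\Psi\in C^0\cap H^1,\quad\Psi(0)\ne0 .
\]
So $v\in C^1\cap H^2(\Sp,N)$, and $\nabla v$ has finitely many zeros, each of which is a branch point. The equation $\cT(v)=0$ now holds on $\Sp$, and Step 2 gives smoothness at $\infty$ if this is not a branch point. Hence $v$ is a $\lambda$-sphere. \hfill$\Box$

\end{document}
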